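\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\TD}{TD}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Flag}{Flag}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Dimension rigidity for Anosov groups}
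\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be the limit set of a Zariski dense projective Anosov subgroup of $\SL_d(\R)$, and let $k$ be its topological dimension. We prove that either the Hausdorff dimension of $\Lambda$ is strictly greater than $k$, or $\Lambda$ is a topological $k$-sphere which is rectifiable and has finite $k$-dimensional measure. This carries the dichotomy of Bowen, Kapovich, and Das--Simmons--Urba\'nski from conformal dynamics to higher rank, with no restriction on $d$, on $k$, or on the isomorphism type of the group.

Without conformality, zooming in on a tangent plane gives no information about the limit set. We work instead with projections of $\Lambda$, and control them by a structure theorem for the limit set in the full flag manifold.
\end{abstract}
\maketitle

\section{Introduction}

The limit curves that Poincar\'e obtained by deforming Fuchsian groups are either circles or very irregular. Bowen \cite{Bowen} turned this observation into a statement about dimension: the limit set of a cocompact quasi-Fuchsian group has Hausdorff dimension greater than one unless it is round. Extensions to higher dimensions were found by Yue \cite{Yue} and Bonk--Kleiner \cite{BK}, and led to the following result. Here $\HD$ and $\TD$ stand for Hausdorff and topological dimension.

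\begin{theorem}[{Kapovich \cite[Theorem 1.3]{Kap}}]\label{kap}
The limit set $\Lambda$ of a nonelementary geometrically finite Kleinian group satisfies $\HD(\Lambda)>\TD(\Lambda)$, unless it is a round sphere.
\end{theorem}

Das, Simmons, and Urba\'nski \cite{DSU}, building on \cite{MU}, showed that one argument gives this dichotomy for Kleinian groups, conformal iterated function systems, and rational maps, provided that the nonradial limit points are negligible. If the two dimensions agree, then the limit set has finite Hausdorff measure. A theorem of Federer then supplies a tangent plane, and the dynamics enlarges a nearly flat piece to the whole limit set.

Conformality is used at both ends of that argument, and it is natural to ask whether the dichotomy depends on it. We study this question for Anosov groups \cite{Lab,GW}, which play the role of convex cocompact groups in higher rank. Roundness cannot be expected. The limit sets of Hitchin groups \cite{Lab} and of groups dividing strictly convex domains \cite{Ben2} are $C^1$ spheres, and they move in continuous families. Pozzetti, Sambarino, and Wienhard \cite{PSW} studied Anosov groups whose limit sets are assumed to be Lipschitz manifolds. In the converse direction, Li, Pan, and Xu \cite{LPX} computed the dimension of limit sets in the projective plane, and Yao answered a question of theirs as follows.

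\begin{theorem}[Yao \cite{Yao}]
An irreducible projective Anosov representation of a closed surface group in $\PGL_3(\R)$ has a limit set of Hausdorff dimension one if and only if it is Hitchin.
\end{theorem}

In this theorem the limit set is a circle from the outset. In general it is only known to be the boundary of a hyperbolic group, and it may be a Menger curve, a Pontryagin surface, or a tree of manifolds. Our main result, Theorem \ref{main}, says that for Zariski dense subgroups of $\SL_d(\R)$ every limit set other than a sphere is a fractal.

The main difficulty appears when $k=\TD(\Lambda)\geq2$. A long group element flattens a piece of $\Lambda$ regardless of its shape, so a tangent plane is compatible with handles at all scales. We show that certain projections of $\Lambda$ to $\R^k$ have no folds. This still allows a handle to hide in a single fiber. We rule that out by a theorem on the limit set in the flag manifold, Theorem \ref{structure}, which holds whatever the dimension of $\Lambda$.

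Several ingredients come from earlier work. The use of Federer's theorem follows \cite{MU,DSU}. In \S\ref{secfinite} we adapt the method by which Li, Pan, and Zhang \cite{LPZ}, following an idea of M.~Wu, computed the dimension of self-affine sets. Both the slab estimate and the comparison of two projections are theirs. Their theorem does not apply to projective maps, so we prove the case that we need. Lemma \ref{semigroup} combines He's sum-product theorem \cite{He} with the covering property behind the blenders of Bonatti and D\'iaz \cite{BD}. Related questions on limit sets in flag manifolds are studied in \cite{DH,DDT}.

\section{Statement of results}

\begin{convention}
Throughout, $d\geq3$, and $\HH^k$ is Hausdorff measure for the round metric on $\PP(\R^d)$. The symbols $\lesssim$ and $\asymp$ denote comparisons up to multiplicative constants. We write $N_\delta(X)$ for the number of $\delta$-balls needed to cover $X$. The singular values of $g\in\SL_d(\R)$ are $\sigma_1(g)\geq\dots\geq\sigma_d(g)$, and $\alpha_i=\log(\sigma_i/\sigma_{i+1})$.
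\end{convention}

A finitely generated group $\Gamma\leq\SL_d(\R)$ is \emph{projective Anosov} if $\alpha_1(\gamma)\geq c|\gamma|-C$ for some $c,C>0$, where $|\gamma|$ is word length. Its \emph{limit set} $\Lambda\subset\PP(\R^d)$ is the closure of the set of attracting fixed points of its elements.

\begin{theorem}\label{main}
Let $\Gamma\leq\SL_d(\R)$ be Zariski dense and projective Anosov, and let $k=\TD(\Lambda)$. Then exactly one of the following holds:
\begin{itemize}
\item[(i)] $\HD(\Lambda)>k$;
\item[(ii)] $\Lambda$ is homeomorphic to $S^k$, it is $k$-rectifiable, and $\HH^k(\Lambda)<\infty$.
\end{itemize}
\end{theorem}

Since $\Lambda$ is homeomorphic to the Gromov boundary $\partial\Gamma$, the formula of Bestvina and Mess \cite{BM} gives the following.

\begin{corollary}
Let $\Gamma$ be a hyperbolic group whose boundary is not a sphere. Every realization of $\Gamma$ as a Zariski dense projective Anosov subgroup of any $\SL_d(\R)$ satisfies $\HD(\Lambda)>\operatorname{vcd}(\Gamma)-1$.
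\end{corollary}

For the second theorem, write complete flags as $\xi=(\xi^1\subset\dots\subset\xi^{d-1})$. An element $\gamma$ is \emph{loxodromic} if its eigenvalues have distinct moduli. It then has attracting and repelling flags $\gamma^\pm$. Let $\LL\subset\Flag(\R^d)$ be the closure of the set of attracting flags of loxodromic elements of $\Gamma$. We say that $\LL$ is \emph{$i$-saturated} if it contains every flag which differs from one of its members only in the $i$-dimensional subspace. Put
\[
\tau=\{i:\LL\text{ is both $i$-saturated and $(d-i)$-saturated}\}.
\]
For a subspace $V$ of codimension $j$, let $\omega_V$ be a unit $j$-covector with kernel $V$, and let
\[
\Delta_V(g)=\frac{\|\wedge^jg\|}{\|\omega_V\circ\wedge^jg\|}\geq1.
\]
This is the factor by which the largest $j$-volume in the image of the unit ball is reduced by projection along $V$.

\begin{theorem}\label{structure}
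Let $\Gamma\leq\SL_d(\R)$ be Zariski dense and projective Anosov. There is $\eta\in\LL$ with the following property. If $j\notin\tau$ and $V=\eta^{d-j}$, then $\log\Delta_V(h)=o(|h|)$ as $h\to\infty$ in $\Gamma$ outside any fixed neighborhood of $\eta^1$ in $\Gamma\cup\partial\Gamma$.
\end{theorem}

\noindent{\bf Possible extensions.} Zariski density is used in each part of the proof. We do not know whether $\HD(\Lambda)=\TD(\Lambda)\geq1$ forces a sphere for every Anosov subgroup of every semisimple group. Nor do we prove that the sphere in (ii) is a Lipschitz submanifold, although it is in the examples above.

Theorem \ref{main} is reduced to Theorem \ref{structure} in \S\S\ref{secfinite}--\ref{secproj}. The latter is proved in \S\S\ref{secstructure}--\ref{secsemigroup}.

\section{Preliminaries}\label{secprelim}

From now on $\Gamma$ is as in Theorem \ref{main}. Let $U(g)=(U_i(g))_i$ be the flag of major axes in a singular value decomposition of $g$. We use two standard estimates \cite[Appendix A]{BPS}. First,
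\begin{equation}\label{drift}
\dist(U_i(gh),U_i(g))\lesssim\|h\|\,\|h^{-1}\|e^{-\alpha_i(g)}.
\end{equation}
Second, if $U_i(h)$ is uniformly transverse to $U_{d-i}(g^{-1})$, then
\begin{equation}\label{product}
\begin{gathered}
\|\wedge^i(gh)\|\asymp\|\wedge^ig\|\,\|\wedge^ih\|,\qquad
\alpha_i(gh)\geq\alpha_i(g)+\alpha_i(h)-O(1),\\
\dist(U_i(gh),U_i(g))\lesssim e^{-\alpha_i(g)}.
\end{gathered}
\end{equation}

\subsection{Shadows}
The group $\Gamma$ is hyperbolic, and $\partial\Gamma$ is equivariantly homeomorphic to $\Lambda$ \cite{KLP,BPS}. Each $y\in\Lambda$ has a hyperplane $y^*$, depending continuously and equivariantly on $y$, with $y^*\cap\Lambda=\{y\}$. If $\gamma_n\to y$, then $U_1(\gamma_n)\to y$ and $U_{d-1}(\gamma_n)\to y^*$. In particular $\Lambda$ has empty interior, so $k\leq d-2$.

For a small $\eps>0$, which we may decrease finitely many times, the \emph{shadow} of $\gamma$ is
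\[
S(\gamma)=\gamma\{x\in\Lambda:\dist(x,U_{d-1}(\gamma^{-1}))\geq\eps\}.
\]
By compactness, for long $\gamma$ a lower bound on this distance amounts to an upper bound on the Gromov product of $x$ and $\gamma^{-1}$. So for large $n$ the shadows with $|\gamma|=n$ cover $\Lambda$, and each meets only boundedly many shadows of length $n+O(1)$. Put
\[
s_j=\sigma_{j+1}/\sigma_1,\qquad \phi(\gamma)=s_1(\gamma)\cdots s_k(\gamma)=\|\wedge^{k+1}\gamma\|/\|\gamma\|^{k+1}.
\]
In affine charts adapted to its singular vectors, $\gamma$ is diagonal with entries $s_j$. Hence $S(\gamma)$ has diameter $O(s_1)$ and is covered by $O(\phi s_k^{-k})$ balls of radius $s_k$. The same count for images of small balls gives
\begin{equation}\label{shadowmass}
\HH^k(S(\gamma))\lesssim\phi(\gamma)\HH^k(\Lambda).
\end{equation}

\subsection{Flags and Schottky sets}
Flags $\xi,\eta$ are \emph{opposite} if $\xi^i\cap\eta^{d-i}=0$ for all $i$. We use the following results of Benoist \cite{Ben}. The set $\LL$ is the unique minimal set of $\Gamma$, and the same is true of its image in each partial flag manifold. Its nonempty open subsets are Zariski dense. The pairs $(\gamma^+,\gamma^-)$ are dense in $\LL\times\LL$. Since $\gamma^n$ maps $(\xi,\gamma^{-n}\eta)$ to $(\gamma^n\xi,\eta)$, it follows that $\Gamma$ is topologically transitive on $\LL\times\LL$. Every $\xi\in\LL$ has $\xi^1\in\Lambda$ and $\xi^{d-1}=(\xi^1)^*$, so $1,d-1\notin\tau$.

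Given a loxodromic $\gamma\in\Gamma$, fix small closed balls $B^\pm$ about $\gamma^\pm$, so that all flags of $B^+$ are opposite to all flags of $B^-$. Let $\Lambda^+=\{\xi^1:\xi\in\LL\cap B^+\}$. Call $a\in\Gamma$ \emph{sharp} if $U(a^{\pm1})\in\frac12B^\pm$ and all $\alpha_i(a)$ exceed a large constant depending on $B^\pm$. Then $a^{\pm1}$ contracts $B^\pm$ into itself. By \eqref{product}, products $g$ of sharp elements have $U(g^{\pm1})\in\frac34B^\pm$, and
\begin{equation}\label{gain}
\alpha_i(ah)\geq\alpha_i(h)+1\quad\text{if $a$ is sharp and $U_i(h)$ belongs to a flag in $B^+$.}
\end{equation}
A \emph{Schottky set} is a finite set $A$ of sharp elements for which the sets $a\Lambda^+$ are disjoint. By \cite[\S4]{Ben} there is a Schottky set $A_0\sqcup\{\gamma^N\}$ such that $A_0$ generates a Zariski dense semigroup. A sequence $\mathbf a=(a_1,a_2,\dots)$ in a Schottky set determines a flag $\xi(\mathbf a)=\lim a_1\cdots a_nB^+\in\LL$. By disjointness, $\mathbf a$ and $\xi(\mathbf a)$ are H\"older functions of the point $\xi(\mathbf a)^1$. In particular $\HD(\Lambda)>0$, and we may assume $k\geq1$.

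If $A$ generates a Zariski dense semigroup and the $a_n$ are independent with a common law of full support, then by Guivarc'h's theorem \cite[Theorem 14.1]{BQ} there is $\kappa>0$ such that
\begin{equation}\label{guivarch}
\operatorname{Prob}\big(\dist(\xi(\mathbf a)^i,P)\leq r\big)\lesssim r^\kappa
\quad\text{for all hyperplanes }P\subset\wedge^i\R^d.
\end{equation}
The same holds for $A^{-1}$.

\section{Fractality or finite measure}\label{secfinite}

\begin{proposition}\label{finite}
Either $\HD(\Lambda)>k$ or $\HH^k(\Lambda)<\infty$.
\end{proposition}

We need the single-scale form of a theorem of Rossi and Shmerkin. Call a probability measure $\mu$ on $[-C,C]$ \emph{$C$-uniformly perfect} if $\mu(B(x,r))\leq\frac12\mu(B(x,Cr))$ for all $x$ and all $r\leq1/C$.

\begin{theorem}[\cite{RS}]\label{RS}
Given $C>1$ and $t<1$, there is $\eps_0>0$ such that the following holds for small $\delta$. If $\mu$ is $C$-uniformly perfect and $E$ is a union of at most $\delta^{-t}$ intervals of length $\delta$, then $\|1_E*\mu\|_2\leq\delta^{\eps_0}\|1_E\|_2$.
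\end{theorem}

Let $Z_n=\sum_{|g|=n}\phi(g)$. Covering by shadows gives $\HH^k(\Lambda)\lesssim\liminf Z_n$. To prove the proposition we assume $Z_n\to\infty$ and $\HD(\Lambda)\leq k$, and derive a contradiction.

\step{Step 1: A measure of large entropy.}
Fix $\gamma$ and $A_0$ as in \S\ref{secprelim}. By Zariski density and compactness there is a finite set $F\subset\Gamma$ with the following property (cf.\ \cite{AMS}). For each $g\in\Gamma$ there are $f,f'\in F$ such that, for every $i$, the top diagonal entry of $\wedge^i(fgf')$ in the eigenbasis of $\gamma$ has modulus $\gtrsim\|\wedge^ig\|$. For a large fixed $N$, the element $a=\gamma^Nfgf'\gamma^N$ is then sharp, and $a\Lambda^+$ misses $A_0\Lambda^+$. Also $\phi(a)\asymp\phi(g)$, $|a|=|g|+O(1)$, and $a\Lambda^+\subset S(a)$.

Each shadow meets boundedly many others, so we obtain Schottky sets $A\supset A_0$ with $\sum_A\phi\gtrsim Z_n$. Choose $a_1,a_2,\dots\in A$ independently, with probabilities proportional to $\phi$. Let $h$ be the entropy of $a_1$, and let $\lambda_j=-\lim\frac1l\log s_j(a_1\cdots a_l)$. Then $0<\lambda_1<\dots<\lambda_{d-1}$, and for large $n$ the estimate \eqref{product} gives
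\begin{equation}\label{entropy}
h-(\lambda_1+\dots+\lambda_k)\geq\log\sum_{a\in A}\phi(a)-O(1)>0.
\end{equation}

Let $X=\xi(\mathbf a)^1$. Let $\eta=\lim b_1^{-1}\cdots b_l^{-1}B^-$, where $(b_l)$ is an independent copy of $\mathbf a$. Let $\pi_j$ be the projection from $\eta^{d-1-j}$, whose target has dimension $j$. Rapaport's Ledrappier--Young formula \cite{Rap} says that for almost every $\eta$ the law of $\pi_jX$ is exact dimensional, with a dimension $D_j$ independent of $\eta$, and that
\[
h=\sum_{j=1}^{d-1}(D_j-D_{j-1})\lambda_j.
\]
Here we used that $X$ determines $a_1$. We have $D:=D_{d-1}\leq k$. Let $m$ be the least index with $D_m<m$. If $D_m=D$, then $h\leq\lambda_1+\dots+\lambda_k$, contrary to \eqref{entropy}. Therefore
\[
D_{m-1}=m-1,\qquad t:=D_m-D_{m-1}<1,\qquad D_m<D.
\]

\step{Step 2: Entropy along slabs.}
Work in an affine chart containing $\Lambda^+$, and write $[Y]_r$ for the dyadic cell of size about $r$ containing $Y$. Fix a small $c>0$. Let $\rho\to0$, $\delta=\rho^{1+c}$, $L=\log(\rho/\delta)$, and $Q=[X]_\rho$. In each cell $Q$ choose a possible value $x_Q$ of $X$, with flag $\xi_Q$. Let $E_j$ be the direction of the affine $j$-plane $\PP(\xi_Q^{j+1})$, and let $w_j=(X-x_Q)\bmod E_j$. With $H$ denoting Shannon entropy, we claim that
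\begin{equation}\label{slab}
H([X]_\delta\mid Q,[w_j]_\delta)\geq D_jL-o(L)\qquad(0\leq j\leq d-2).
\end{equation}

For $j\geq1$, choose $l$ proportional to $L$ so that $g=a_1\cdots a_l$ satisfies $s_j(g)\geq\rho^{1-c}$ and $s_{j+1}(g)\leq\delta$ with probability $1-o(1)$. Then $g\Lambda^+$ is within $O(\delta)$ of the plane $\PP(U_{j+1}(g))$. This plane makes an angle $O(\delta/\rho)$ with $E_j$, by \eqref{product} and H\"older continuity, and $\pi_j$ is uniformly bi-Lipschitz on it near $\Lambda^+$. So $g$, $\eta$, and $[\pi_jX]_\rho$ determine $Q$ and $[w_j]_\delta$ up to boundedly many choices. Up to $o(L)$, the left side of \eqref{slab} is therefore at least
\[
H([\pi_jX]_\delta\mid[\pi_jX]_\rho,g,\eta)
=D_jL+o(L)+H(g\mid[\pi_jX]_\delta,\eta)-H(g\mid[\pi_jX]_\rho,\eta).
\]
Expand the last two terms one letter at a time, and apply $(a_1\cdots a_{i-1})^{-1}$ in the $i$th summand. This preserves the joint law of $\eta$ and the remaining letters. It turns both partitions into partitions whose mesh tends to zero in probability, uniformly in $i\leq l$. Every summand is thus $H(a_1\mid\pi_jX,\eta)+o(1)$, and \eqref{slab} follows.

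Let $u_\eta$ be the affine function vanishing on the hyperplane $\xi_Q^m+\eta^{d-m-1}$, normalized to have slope one along a fixed unit vector of $E_m$ orthogonal to $E_{m-1}$. On $Q$, it is a function of $\pi_m$ up to an error $O(\rho^2)$. Write $w=w_m$. The pair $(u_\eta,w)$ is bi-Lipschitz equivalent to $w_{m-1}$, and $(\pi_mX,w)$ is bi-Lipschitz equivalent to $X$. Taking all variables at scale $\delta$ and using \eqref{slab}, we get
\begin{align*}
H(u_\eta\mid Q,\eta)&\leq H(\pi_mX\mid Q,\eta)-H(X\mid Q,w_{m-1})+O(1)\leq tL+o(L),\\
H(u_\eta\mid Q,\eta,w)&\geq H(X\mid Q,w)-(m-1)L-O(1)\geq tL-o(L).
\end{align*}
Hence the mutual information satisfies
\begin{equation}\label{information}
I([u_\eta]_\delta;[w]_\delta\mid Q,\eta)=o(L).
\end{equation}

We also need to know that $w$ is spread out. Fix a small $\beta>0$ and let $r=\rho e^{-\beta L}$. By exact dimensionality, with probability $1-o(1)$ the cell $[X]_r$ has conditional mass $(r/\rho)^{D+o(1)}$ in $Q$, while $[\pi_mX]_r$ is one of $(\rho/r)^{D_m+o(1)}$ cells determined by $Q$ and $\eta$. So with probability $1-o(1)$ the cell $[w]_r$ has conditional mass at most $(r/\rho)^{(D-D_m)/2}$. Call such values of $w$ \emph{light}.

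\step{Step 3: Comparing two projections.}
Let $\eta'$ be an independent copy of $\eta$. Then $\theta_{\eta'}=u_{\eta'}-u_\eta$ is a linear function of $w$. We claim that, for fixed $Q,\eta$ and a unit vector $v$, the law of $\theta_{\eta'}(v)$ is uniformly perfect with a uniform constant.

Up to an affine map of bounded distortion, $\theta_{\eta'}(v)$ is a ratio $P/P_0$ of orthonormal linear forms in the Pl\"ucker coordinates of $(\eta')^{d-m-1}$, where $P_0$ is the pairing with an $(m+1)$-space from $B^+$. These ratios form a compact family, whose laws satisfy a uniform Frostman bound by \eqref{guivarch}. Composing with $b^{-1}$, $b\in A$, gives an affine function of another member of the family, with slope bounded below. Given an interval of radius $s$, stop the coding of $\eta'$ when the oscillation on the cylinder first falls below $C's$, where $C'$ is large. Each stopped cylinder meeting the interval maps into its $(C'+1)$-fold dilate, and gives the interval at most half of its mass. This proves the claim.

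Now let $X,X'$ be conditionally independent copies given $(Q,\eta,\eta',[u_{\eta'}]_\delta)$. Let $u,w$ and $u',w'$ be their values of $u_\eta,w$, rounded to scale $\delta$. Then
\[
u'=u+\theta_{\eta'}(w-w')+O(\delta).
\]
Given $(Q,\eta)$, the relative entropy of the law of $(u,w,\eta',w')$ with respect to the product of its marginals is, on average,
\[
I(u;w\mid Q,\eta)+I(w';u,w,\eta'\mid Q,\eta)=o(L).
\]
Indeed, the second term is at most $I(w';[u_{\eta'}]_\delta\mid Q,\eta')$, so \eqref{information} applies to both.

Fix $t<t'<t''<1$. With probability bounded below, the value $u$ has conditional mass at least $e^{-t'L}$. Sorting these masses into $O(1/\beta)$ classes, we find sets $E=E(Q,\eta)$ of at most $e^{t'L}$ cells, with masses agreeing up to a factor $e^{\beta L}$, such that $\operatorname{Prob}(u\in E)\gtrsim1$. By Cauchy--Schwarz, $\operatorname{Prob}(u,u'\in E)\gtrsim1$. So the event
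\[
u\in E,\qquad u+\theta_{\eta'}(w-w')\in E+O(\delta),\qquad w,w'\text{ are light}
\]
has probability bounded below. Under the product law, its part with $|w-w'|\leq r$ has exponentially small probability in $L$, by lightness. Theorem \ref{RS} with exponent $t''$, rescaled by $|w-w'|$, bounds the remaining part by $O(e^{\beta L-\eps_0(1-\beta)L})$. For small $\beta$ this is also exponentially small. The relative entropy is therefore $\gtrsim L$. This contradiction proves Proposition \ref{finite}. \qed

\section{Proof of Theorem \ref{main} assuming Theorem \ref{structure}}\label{secproj}

By Proposition \ref{finite} we may assume that $\HH^k(\Lambda)<\infty$. We use the Besicovitch--Federer projection theorem, the density theorems, and Eilenberg's coarea inequality, as found in \cite{Mat}. The last of these shows that the number of points in a fiber of a Lipschitz map to $\R^k$ is integrable.

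\step{Step 1: Essential values and rectifiability.}
Let $O\subset\Lambda$ be relatively open, let $f:\overline O\to\R^k$ be continuous, and let $p\notin f(\partial O)$. Write $c(O,p)\in\check H^k(\overline O,\partial O;\mathbb Z)$ for the pullback of the generator of $H^k(\R^k,\R^k\setminus\{p\})$. This class is invariant under homotopies which keep $p$ off the image of $\partial O$. If disjoint open sets $O_i\subset O$ cover the fiber over $p$, it is the sum of the images of the classes $c(O_i,p)$.

\begin{definition}
We call $p$ an \emph{essential value on $O$} if $c(O,p)\neq0$. An isolated point $x$ of a fiber is an \emph{essential point} if $f(x)$ is an essential value on all small neighborhoods of $x$.

A point $x$ at which $\Lambda$ has an approximate tangent plane $T_x$ is \emph{regular} if the following holds. For each smooth $f$ with $df$ injective on $T_x$, there is $C$ such that the proportion of $p\in B(f(x),r)$ which are essential values on some open subset of $\Lambda\cap B(x,Cr)$ tends to $1$ as $r\to0$.
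\end{definition}

The set of regular points is $\Gamma$-invariant. A finite fiber over an essential value contains an essential point.

\begin{lemma}\label{regular}
\textup{(i)} For smooth $f$, almost every essential point $x$ at which $T_x$ exists and $df|T_x$ is injective is regular.

\textup{(ii)} The regular points have positive measure, and $\Lambda$ is rectifiable.
\end{lemma}

\begin{proof}
(i) Up to a null set, these points form countably many sets $Y$ of the following kind. The set $Y$ lies in a $C^1$ submanifold $\Sigma$ on which $f$ is a chart, and for some $\rho>0$ each $z\in Y$ is the only point of its fiber in $\Lambda\cap\overline B(z,\rho)$ and has $c(\Lambda\cap B(z,\rho),f(z))\neq0$. Let $x\in Y$ be a point where $Y$ has outer density one in $\Sigma$ and $\Lambda\setminus\Sigma$ has density zero.

Let $f_1$ be smooth with $df_1|T_x$ injective. After an affine change of its target, it agrees with $f$ to first order along $\Sigma$ at $x$. Put $f_s=(1-s)f+sf_1$. By Eilenberg's inequality there is a radius $r'\in[Cr,2Cr]$ with $\HH^{k-1}((\Lambda\setminus\Sigma)\cap\partial B(x,r'))=o(r^{k-1})$. The track of this set under the homotopy has measure $o(r^k)$. For large $C$, the track of $\Sigma\cap\partial B(x,r')$ misses $B(f(x),r)$. Every point of $f(Y)\cap B(f(x),r)$ outside the tracks is an essential value on $\Lambda\cap B(x,r')$ for $f$, and hence for $f_1$.

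(ii) We first follow Federer \cite{Fed}. Choose affine coordinates in which all coordinate $k$-projections of the purely unrectifiable part of $\Lambda$ are null. Take a fine cubical grid whose skeleton of codimension $k+1$ misses $\Lambda$, and retract the complement of that skeleton onto the dual $k$-skeleton. Suppose that the center of no dual $k$-cell were an essential value. By Hopf's extension theorem \cite{HW}, we could push the image into the $(k-1)$-skeleton. For fine grids this contradicts $\TD(\Lambda)=k$. The fiber over a center lies in a face of codimension $k$. Near it the retraction is homotopic, with the same fiber, to a coordinate projection. So some coordinate projection has an open set of essential values. Part (i) and the area formula give a set of regular points of positive measure.

Let $R$ be the rectifiable part of $\Lambda$, and regard $T_x$ as a unit vector of $\wedge^{k+1}\R^d$. By irreducibility, no nonzero $e\in\End(\wedge^{k+1}\R^d)$ annihilates almost all $T_x$. By compactness, if $\eps$ is small then
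\[
\int_{R\cap\{\dist(x,y^*)>2\eps\}}|eT_x|\,d\HH^k\gtrsim\|e\|\qquad\text{for all $e$ and all $y\in\Lambda$}.
\]
Taking $e=\wedge^{k+1}\gamma$ gives $\HH^k(R\cap S(\gamma))\gtrsim\phi(\gamma)$ for long $\gamma$. Cover a compact set $K\subset\Lambda\setminus R$ by small shadows. By \eqref{shadowmass}, $\HH^k(K)\lesssim\HH^k(R\cap O)$ for every neighborhood $O$ of $K$. So $\HH^k(K)=0$.
\end{proof}

\step{Step 2: Projections without folds.}
Let $M=\{\eta^{d-k-1}:\eta\in\LL\}$. Each $V\in M$ contains exactly one point $y_V$ of $\Lambda$, and $V\subset y_V^*$. Let $\ell_V$ be a unit linear form with kernel $y_V^*$. The map
\[
\pi_V(x)=(x\bmod V)/\ell_V(x)
\]
sends $\Lambda\setminus\{y_V\}$ to a Euclidean affine $k$-space. It conjugates $\gamma$ to an affine map from the target of $\pi_{\gamma^{-1}V}$ to that of $\pi_V$, with Jacobian
\begin{equation}\label{jacobian}
J_V(\gamma)=\frac{\|\omega_V\circ\wedge^{k+1}\gamma\|}{\|\ell_V\circ\gamma\|^{k+1}}\geq\frac{\phi(\gamma)}{\Delta_V(\gamma)}.
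\end{equation}
Say that $\pi_V$ has a \emph{fold} if some value is essential on two open sets with disjoint closures.

\begin{lemma}\label{nofold}
Let $V\in M$, and let $K\subset\Lambda\setminus\{y_V\}$ be compact.
\begin{itemize}
\item[(i)] Every nonempty open subset of $\Lambda$ contains an open set on which $\pi_V$ has an essential value.
\item[(ii)] If $\gamma$ is long and $S(\gamma)$ meets $K$, then there is a set $P_\gamma$ of essential values on an open subset of $S(\gamma)$ with $|P_\gamma|\gtrsim J_V(\gamma)\gtrsim|\pi_VS(\gamma)|$.
\item[(iii)] $\pi_V$ has no fold.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $M$ is Zariski dense, one of its members is transverse to the tangent plane at a regular point. So all members of some open set $M_0\subset M$ have an essential value on a fixed open set $O_0$. Write $V=\eta^{d-k-1}$. Choose a loxodromic $\gamma$ such that $\gamma^-$ lies over $M_0$, and $\gamma^+$ is opposite to $\eta$ and lies over the given open set. For large $n$, $\gamma^{-n}V\in M_0$ and $\gamma^nO_0$ lies in the given set.

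(ii) The hyperplane $\gamma^{-1}y_V^*$ is within $o(1)$ of $U_{d-1}(\gamma^{-1})$. Hence $\pi_{\gamma^{-1}V}$ is uniformly bounded on $\gamma^{-1}S(\gamma)$. By (i) and the compactness of $M$, if $\eps$ is small it has there a ball of essential values of radius $\gtrsim1$. Now apply $\gamma$.

(iii) Having a fold is an open invariant condition. If it holds somewhere in $M$, it holds throughout $M$ by minimality. Then in (ii) we can arrange that each point of $P_\gamma$ has two preimages in $S(\gamma)$. Take $K$ with nonempty interior, and sum over the shadows of length $n$ which meet $K$. The function $\sum1_{P_\gamma}$ is dominated by a multiple of the number of preimages in a neighborhood of $K$. Where this number is finite, the function vanishes for large $n$. So $\sum|P_\gamma|\to0$. But $\sum|P_\gamma|\gtrsim|\pi_VK|>0$.
\end{proof}

Let $\eta$ be as in Theorem \ref{structure}, let $V=\eta^{d-k-1}$, and write $\pi=\pi_V$. Fix an open set $O$ and a closed cube $B_0$ of essential values on $O$. Put
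\[
K=O\cap\pi^{-1}B_0,\qquad K^\circ=O\cap\pi^{-1}(\operatorname{int}B_0).
\]
Then $K$ is compact. For almost every $p\in B_0$ the fiber in $K$ is finite. Such a fiber contains exactly one essential point $u(p)$, because there is no fold. Since essential values persist, $u$ is continuous on its domain. By Lemma \ref{nofold}(i), its image is dense in $K^\circ$. Moreover,
\begin{equation}\label{connected}
u(p)\text{ and }u(p')\text{ lie in one component of }K\cap\pi^{-1}[p,p'].
\end{equation}
Otherwise, cover this compact set by disjoint open sets $O_1\ni u(p)$ and $O_2\ni u(p')$ in $O$. Then $c(O_1,p')=0$ and $c(O_2,p')=c(O_2,p)=0$, so $c(O,p')=0$.

\step{Step 3: $k+1\notin\tau$.}
Suppose that $k+1\in\tau$. Choose affine coordinates $(b,s,z)\in\R^{k-1}\times\R\times\R$ for the projection from $\eta^{d-k-2}$, such that $\pi=(b,s)$ and $b$ is the projection from $\eta^{d-k}$. Since $\LL$ is $(d-k-1)$-saturated, each map $f_m=(b,z-ms)$, $m\in\R$, is a projection from a member of $M$. If $d\pi|T_x$ is injective, let the \emph{slope} of $x$ be the unique $m$ for which $df_m|T_x$ is not injective.

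Consider two such points which are regular and have the same $b$ and different $s$. The slope $m$ of their secant in the $(s,z)$-plane equals the slope of one of the two points. Otherwise they would give a fold of $f_m$.

The support of the distribution of $(x,T_x)$ over regular points is $\Gamma$-invariant, so it contains $(\xi^1,\xi^{k+1})$ for all $\xi\in\LL$. Take $\xi$ opposite to $\eta$ with $\xi^1\in K^\circ$. Since $\LL$ is $(k+1)$-saturated, we can rotate $\xi^{k+1}$ to have any slope. So for every $C$, the regular points of $K^\circ$ with slope greater than $C$ have a $\pi$-image of positive measure.

By Fubini and Lemma \ref{regular}, we can find two such points $x_1,x_2$ with the same $b$ and distinct nearby values of $s$, and a regular point $x_3=u(b,s_3)$ with $d\pi|T_{x_3}$ injective and $s_3$ at a definite distance from both values. The secants $x_1x_3$ and $x_2x_3$ have slopes bounded in terms of $K$. For large $C$, both must equal the slope of $x_3$. The three points are then collinear in the $(s,z)$-plane. So the secant $x_1x_2$ also has slope less than $C$, a contradiction.

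\step{Step 4: The limit set is a sphere.}
Theorem \ref{structure} now gives $\Delta_V(\gamma)=e^{o(|\gamma|)}$ for shadows which meet $K$. Let $B\subset B_0$ be a cube of small side $r$. Choose $n\asymp\log(1/r)$ so that shadows of length $n$ have diameter at most $r$, and consider those meeting $K\cap\pi^{-1}B$. Their sets $P_\gamma$ lie in a bounded dilate of $B$. They have bounded overlap, since disjoint shadows have disjoint sets $P_\gamma$. By \eqref{shadowmass} and \eqref{jacobian},
\[
\HH^k(K\cap\pi^{-1}B)\lesssim e^{o(n)}\sum|P_\gamma|\lesssim r^{k-1/2}.
\]
By \eqref{connected}, $\dist(u(p),u(p'))\leq\HH^1(K\cap\pi^{-1}[p,p'])$. Changing one coordinate at a time and applying Eilenberg's inequality, we obtain
\[
\frac1{|B|^2}\int_B\int_B\dist(u(p),u(p'))\,dp\,dp'\lesssim r^{1-k}\HH^k(K\cap\pi^{-1}B)\lesssim r^{1/2}.
\]
By Campanato's criterion, $u$ extends to a continuous section of $\pi$ over $B_0$. Its image is closed and dense in $K^\circ$. Hence $K^\circ$ is an open $k$-cell.

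Take a loxodromic $\gamma$ whose attracting point lies in a small open cell $O_1\subset K^\circ$ and whose repelling point $y$ is outside $\overline{O_1}$. After passing to a power, $\Lambda\setminus\{y\}$ is the increasing union of the cells $\gamma^{-n}O_1$. By Brown's theorem \cite{Brown} it is homeomorphic to $\R^k$, so $\Lambda\cong S^k$. \qed

\section{Proof of Theorem \ref{structure}}\label{secstructure}

The idea is that failure of the theorem produces many group elements for which some gap $\alpha_i$ with $i\notin\tau$ is bounded. Their limits enlarge $\LL$ until it is saturated in a new direction. We need the following lemma, which is proved in \S\ref{secsemigroup}.

\begin{lemma}\label{semigroup}
Let $H$ be a Zariski dense subsemigroup of $\PGL_m(\R)$ containing a bounded set of positive lower box dimension. Then every nonempty closed $H$-invariant subset of $\Flag(\R^m)$ has nonempty interior.
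\end{lemma}

\step{Step 1: Relative positions.}
Opposite flags $\xi,\eta$ determine lines $L_i=\xi^i\cap\eta^{d+1-i}$. For a permutation $w$, let $w(\xi,\eta)$ be the flag with subspaces $L_{w(1)}+\dots+L_{w(i)}$. A flag has \emph{position $w$ relative to $\xi$} if it lies in the orbit of $w(\xi,\eta)$ under the unipotent stabilizer of $\xi$. Let
\[
\mathcal W=\{w:w(\xi,\eta)\in\LL\text{ for all opposite }\xi,\eta\in\LL\}.
\]
For $\sigma\subset\{2,\dots,d-2\}$, let $W_\sigma$ be generated by the transpositions $(i,i+1)$, $i\in\sigma$. Let $w_\sigma$ be its longest element, and put $\sigma^*=d-\sigma$. Exchanging $L_i$ and $L_{i+1}$ changes only $\xi^i$ and $\eta^{d-i}$. So $W_\tau$ acts on the opposite pairs in $\LL$, and
\begin{equation}\label{left}
W_\tau\mathcal W=\mathcal W.
\end{equation}

If $w\notin\mathcal W$, the opposite pairs with $w(\xi,\eta)\notin\LL$ form a nonempty open invariant subset of $\LL\times\LL$, which is dense by transitivity. We may therefore fix a loxodromic $\gamma$ with $w(\gamma^+,\gamma^-)\notin\LL$ for all $w\notin\mathcal W$. Let $A$ be a Schottky set which contains $\gamma^N$ and generates a Zariski dense semigroup. Give $A^{\mathbb N}$ the uniform Bernoulli measure, and let $\nu$ be the law of $\xi(\mathbf a)^1$.

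\begin{lemma}\label{position}
If $\mathbf a$ contains arbitrarily long runs of $\gamma^N$, then every flag of $\LL$ has position in $\mathcal W$ relative to $\xi=\xi(\mathbf a)$.
\end{lemma}

\begin{proof}
Write the flag as $v\cdot w(\xi,\gamma^-)$, with $v$ unipotent and fixing $\xi$. Let $g_n$ be prefixes of $\mathbf a$ ending in the middle of longer and longer runs. Then $g_n^{-1}(\xi,\gamma^-)\to(\gamma^+,\gamma^-)$. In the frames determined by $g_n^{-1}(\xi,\gamma^-)$ and $(\xi,\gamma^-)$, the map $g_n$ is diagonal with entries of size $\asymp\sigma_i(g_n)$. So $g_n^{-1}vg_n\to1$, and $w(\gamma^+,\gamma^-)\in\LL$.
\end{proof}

\step{Step 2: Perspectivities.}
A \emph{$\sigma$-residue} $\RR$ is the set of flags with prescribed subspaces $\xi^i$, $i\notin\sigma$. Its \emph{blocks} are the successive quotients $U=\xi^b/\xi^a$ of these subspaces which have dimension at least two. Thus $\RR=\prod_U\Flag(U)$.

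A flag $\eta$, or its $\sigma^*$-residue, is \emph{opposite} to $\RR$ if $\eta^{d-i}\cap\xi^i=0$ for $i\notin\sigma$. It then induces a flag on each block, giving a point $p_\RR(\eta)\in\RR$ which depends continuously on $\eta$. If $\xi\in\RR$ is opposite to $\eta$, then $p_\RR(\eta)=w_\sigma(\xi,\eta)$. On an opposite residue, $p_\RR$ is a bijection induced by isomorphisms of blocks, called a \emph{perspectivity}. By continuity, if $w_\sigma\in\mathcal W$ and $\RR$ meets $\LL$, then
\begin{equation}\label{perspective}
p_\RR(\eta)\in\LL\quad\text{for all $\eta\in\LL$ opposite to }\RR.
\end{equation}

\begin{lemma}\label{twosided}
If $w_\sigma,w_{\sigma^*}\in\mathcal W$, then $\sigma\subset\tau$.
\end{lemma}

\begin{proof}
By \eqref{perspective}, perspectivities between residues which meet $\LL$ are bijective on $\LL$. Fix opposite residues $\RR,\RR'$ meeting $\LL$, and let $G_0\leq\prod_U\PGL(U)$ be the stabilizer of $\LL\cap\RR$. It is closed. It contains $p_\RR\circ p_{\RR'}\circ g$ for every $g\in\Gamma$ with $g\RR$ opposite to $\RR'$, so it is Zariski dense. Its Lie algebra is therefore a sum of simple factors, and its image in the product of the remaining factors is discrete.

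Suppose that a block $U=\xi^b/\xi^a$ is among the remaining ones. The composite perspectivity $\RR\to\RR_1'\to\RR_1\to\RR'\to\RR$ is then trivial on $U$ whenever $\RR_1,\RR_1'$ meet $\LL$ and are close to $\RR,\RR'$. By Zariski density it is trivial whenever it is defined. But take a basis $(e_i)$ adapted to $\RR,\RR'$, and move these residues by small elementary matrices in positions $(a+1,1)$ and $(1,a+1)$ respectively. The composite then multiplies $e_{a+1}$ by a scalar other than $1$, and fixes the other basis vectors of $U$. So no factor remains, and $\RR\subset\LL$. Likewise $\RR'\subset\LL$.
\end{proof}

\step{Step 3: Limits of group elements.}
Suppose $g_n\in\Gamma$ has $\alpha_i(g_n)$ bounded for $i\in\sigma$ and tending to infinity for $i\notin\sigma$. The singular value decomposition gives, along a subsequence, a $\sigma$-residue $\RR$, a $\sigma^*$-residue $\RR'$, and a bijection $e:\RR'\to\RR$ induced by projective isomorphisms of blocks, such that
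\[
g_n\xi\to e(p_{\RR'}\xi),\qquad g_n^{-1}\eta\to e^{-1}(p_\RR\eta)
\]
for $\xi$ opposite to $\RR'$ and $\eta$ opposite to $\RR$. We call $e$ a \emph{limit of type $\sigma$}. Its \emph{attracting point} is the line common to the flags of $\RR$. Both limit maps preserve $\LL$, so $\LL\cap\RR$ is Zariski dense in $\RR$.

The set of limits is stable under multiplication by $\Gamma$ on both sides. It is also stable under composition through a perspectivity, when the target of one limit is opposite to the source of the next. The isomorphism onto a block $U=\xi^b/\xi^a$ is recorded by the linear map $e_U=\lim\wedge^{a+1}g_n/\|\wedge^{a+1}g_n\|$, whose image is $(\wedge^a\xi^a)\wedge\xi^b\cong U$. Composition of limits corresponds to composition of these linear maps.

\begin{lemma}\label{onesided}
Suppose that $w_\sigma\in\mathcal W$, and that the attracting points of limits of type $\sigma$ form a set of positive outer $\nu$-measure. Then $\sigma\subset\tau$.
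\end{lemma}

\begin{proof}
Choose a limit $e_*$ such that the attracting points of the limits in each of its neighborhoods have positive outer measure. Multiplying it by an element of $\Gamma$, we get a limit $e_0:\RR'\to\RR$ with $\RR,\RR'$ opposite. The maps $f^{-1}\circ p_\RR$, where $f$ runs over the limits from $\RR'$ to $\RR$, form a semigroup $H$ which acts on $\RR'$ and preserves $\LL\cap\RR'$. Taking $f=e_0ge_0$, $g\in\Gamma$, shows that $H$ is Zariski dense. Fix a block $U$, and identify the blocks of $\RR$ and $\RR'$ by the perspectivity. Let $Y\subset\Flag(U)$ be the projection of $\LL\cap\RR'$.

We first show that $Y$ has interior. Fix a generic $g'\in\Gamma$. For a limit $e$ near $e_*$, consider
\[
E=e_U\circ\wedge^{a+1}g':U\to\wedge^{a+1}\R^d,\qquad P_g=(e_0)_U\circ\wedge^{a+1}g.
\]
Up to a fixed factor, the projective class $[P_gE]$ is the $U$-component of $e_0geg'e_0$. The image of $E$ determines, in a Lipschitz manner, a proper subspace of $\R^d$ containing the attracting point of $e$. By \eqref{guivarch}, the classes $[E]$ form a set of positive lower box dimension.

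For finitely many generic $g\in\Gamma$, the map $[E]\mapsto([P_gE])_g$ is an immersion at the class coming from $e_*$. To see this, suppose that $P_g\dot E$ is proportional to $P_gE$ for all generic $g\in\Gamma$, and hence for generic $g\in\SL_d(\R)$. View $Ev$ and $\dot Ev$, for $v\in U$, as linear forms on the dual Grassmannian. Then $(\dot Ev)(Ev')=(\dot Ev')(Ev)$ in its homogeneous coordinate ring. This ring is factorial and $\dim U\geq2$, so $\dot E$ is a multiple of $E$. It follows that the union of the finitely many sets $\{[P_gE]\}$ has positive lower box dimension. Lemma \ref{semigroup}, applied to the image of $H$ in $\PGL(U)$, shows that $Y$ has interior.

Next we show that $Y=\Flag(U)$. For a $\sigma$-residue $\RR_1$, let $Y(\RR_1)$ be the closure of the set of $U$-components of $p_{\RR_1}(\eta)$, where $\eta\in\LL$ is opposite to $\RR_1$. This set is $\Gamma$-equivariant. It contains the perspective copy of $Y$ whenever $\RR_1$ is opposite to $\RR'$. By \eqref{perspective}, some flag of $\LL\cap\RR$ has its $U$-component in the interior of $Y$. Choose a loxodromic $g$ with $g^+$ near that flag and $g^-$ opposite to $\RR$. For all $z$ in a dense open subset of $\Flag(U)$, the flags $g^nz$ converge to the $U$-component of $g^+$. So $g^nz\in Y(g^n\RR)$ for large $n$, and $Y(\RR)=\Flag(U)$. Since $e_0^{-1}\circ p_\RR$ preserves $\LL$, we get $Y=\Flag(U)$.

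By minimality, the intersection of $\LL$ with every $\sigma^*$-residue that it meets projects onto each factor. Apply this to the residue of $\gamma^+$. By Lemma \ref{position}, for each block $U$ there is $w_U\in\mathcal W\cap W_{\sigma^*}$ which reverses that block. Start with $\xi=\gamma^+$, and for each block in turn replace $\xi$ by $w_U(\xi,\eta)$ with $\eta\in\LL$ generic. The new flags are Zariski dense in a Schubert cell whose closure contains the old flag. So we can make the $U$-component opposite to that of $\gamma^+$ while keeping this property in the earlier blocks. The final flag has position $w_{\sigma^*}$. Hence $w_{\sigma^*}\in\mathcal W$, and Lemma \ref{twosided} applies.
\end{proof}

\step{Step 4: A stopping time.}
Choose a sequence $(b_n)$ in $A$ in which every word occurs with its expected frequency. Put
\[
G_n=b_n\cdots b_1,\qquad \eta=\lim G_n^{-1}B^-\in\LL.
\]
Then $G_n\eta\in B^-$ for all $n$. Suppose that the theorem fails for this $\eta$. There are then $j\notin\tau$, $c>0$, and elements $h$ of length $T\to\infty$ which stay away from $\eta^1$ and satisfy $\Delta_V(h)\geq e^{cT}$, where $V=\eta^{d-j}$.

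For each such $h$ take a geodesic $1=h_0,\dots,h_T=h$, and put
\[
m(n,s)=\min_{i\notin\tau}\alpha_i(G_nh_s).
\]
Fix a small $\eps_1>0$. For $n\geq n_0$, let $t(n)$ be the largest $t\leq T$ such that $\sum_{s\leq t}e^{-m(n,s)}\leq\eps_1$. By \eqref{drift}, for $s\leq t(n)$ and $i\notin\tau$, the space $U_i(G_nh_s)$ is within $O(\eps_1)$ of $U_i(G_n)$. In particular it belongs to a flag in $B^+$. This has two consequences.

First, \eqref{gain} gives $m(n+1,s)\geq m(n,s)+1$ for $s\leq t(n)$. So $t$ is nondecreasing, and
\begin{equation}\label{tail}
\sum_{s\leq t(n-l)}e^{-m(n,s)}\leq\eps_1e^{-l}\qquad(0\leq l\leq n-n_0).
\end{equation}
Second, $G_nV$ is uniformly transverse to $U_j(G_nh_{t(n)})$. Hence $\Delta_{G_nV}(G_nh_{t(n)})\lesssim1$, and $\Delta_V(h_{t(n)})\leq e^{Cn}$. It follows that $t(n)<T$ for $n\leq c'T$, with $c'>0$ fixed.

By the maximal inequality for the increments of $t$, there is a fixed $C_1$ such that at least half of the integers $n\leq c'T$ satisfy
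\begin{equation}\label{good}
t(n)-t(n-l)\leq C_1l\qquad(0\leq l\leq n-n_0).
\end{equation}
Call such $n$ \emph{good}. For good $n$, the at most $C_1+1$ terms $e^{-m(n,s)}$ with $t(n-1)<s\leq t(n)+1$ sum to at least $\eps_1/2$. Since $m(n,\cdot)$ is Lipschitz, $m(n,t(n))$ is bounded.

\step{Step 5: Finishing the proof.}
Let $\Omega\subset A^{\mathbb N}$ be the set of limits of the words $(b_n,b_{n-1},\dots,b_1)$ as $n\to\infty$ through integers which are good for some $h$. These integers have upper density at least $1/2$. By the choice of $(b_n)$, the closed set $\Omega$ has measure at least $1/2$.

Fix $\mathbf a\in\Omega$. Along a corresponding subsequence, $G_nh_{t(n)}$ converges to a limit $e:\RR'\to\RR$ of some type $\sigma$. Indeed, $G_n^{-1}\to\eta^1$ while $h$ stays away from $\eta^1$, so these words have length tending to infinity and $1,d-1\notin\sigma$. Since $m(n,t(n))$ is bounded, $\sigma\not\subset\tau$.

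For fixed $l$, the element $G_nh_{t(n-l)}$ differs from $G_nh_{t(n)}$ by a bounded factor on the right, by \eqref{good}. So its flags of major axes accumulate in $\RR$. By \eqref{tail}, \eqref{drift}, and \eqref{product}, their subspaces of dimension $i\notin\tau$ are in the limit within $O(e^{-l})$ of those of $\xi(\mathbf a)$. Letting $l\to\infty$, we find a flag in $\RR$ which agrees with $\xi(\mathbf a)$ in all dimensions outside $\tau$. Its position $v$ relative to $\xi(\mathbf a)$ lies in $W_\tau$. In particular, the attracting point of $e$ is $\xi(\mathbf a)^1$.

Choose a type $\sigma$ which occurs for a set of $\mathbf a$ of positive outer measure, and one such $\mathbf a$ with arbitrarily long runs of $\gamma^N$. A generic flag of $\RR$ has position $v'w_\sigma$, where $v'$ is the shortest element of $vW_\sigma$. Thus $v'\in W_\tau$. Since $\LL\cap\RR$ is Zariski dense in $\RR$, Lemma \ref{position} gives $v'w_\sigma\in\mathcal W$. By \eqref{left}, $w_\sigma\in\mathcal W$. Lemma \ref{onesided} now gives $\sigma\subset\tau$, a contradiction. \qed

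\section{Proof of Lemma \ref{semigroup}}\label{secsemigroup}

We use the following case of He's theorem.

\begin{theorem}[{\cite[Theorem 3]{He}}]\label{He}
Given $\kappa>0$ and $s<n$, there is $\eps_0>0$ with the following property. Let $X\subset\R^n$ and $\mathcal A\subset\End(\R^n)$ be bounded sets with $N_\rho\gtrsim\rho^{-\kappa}$ for all $\rho\leq1$, and suppose that $\mathcal A$ spans $\End(\R^n)$. If $\delta$ is small and $N_\delta(X)\leq\delta^{-s}$, then
\[
N_\delta(X+X)+\sup_{a\in\mathcal A}N_\delta(X+aX)\geq\delta^{-\eps_0}N_\delta(X).
\]
\end{theorem}

We may assume that $H$ is closed. Let $K_0\subset H$ be compact, of lower box dimension greater than $\kappa>0$. Put $\g=\mathfrak{sl}_m(\R)$ and $n=\dim\g$. By Zariski density, $\Ad(H)$ spans $\End(\g)$.

\step{Step 1: Tangent sets of almost full dimension.}
Say that a compact set $X\subset\g$ is \emph{tangent} to a compact set $K\subset H$ at $q$ if there are $q_i\to q$ and $r_i\to0$ such that each $x\in X$ is a limit of points $x_i$ with $\exp(r_ix_i)q_i\in K$. Multiplication shows that, for $a_1,\dots,a_l\in H$, the set
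\begin{equation}\label{sum}
X+\Ad(qa_1)X+\dots+\Ad(qa_1\cdots qa_l)X
\end{equation}
is tangent to $Ka_1K\cdots a_lK$.

Let $D>\kappa$ be the supremum of the Assouad dimensions of compact subsets of $H$. By Furstenberg's theorem on microsets \cite{Fur}, for each $\eps>0$ there is a tangent set $X$ with $\HD(X)>D-\eps$. Let $K_1$ consist of $K_0$ and finitely many elements of $H$ whose adjoints span $\End(\g)$. By \eqref{sum},
\[
N_\delta(X+\Ad(qa)X)\lesssim\delta^{-D-\eps}\quad\text{uniformly for }a\in K_1.
\]
By the Pl\"unnecke--Ruzsa inequality, $N_\delta(X+X)\lesssim\delta^{-D-3\eps}$. If $D<n$ and $\eps$ is small, this contradicts Theorem \ref{He}. So $D=n$.

Fix a small $\eps>0$, depending only on $n$ and $\kappa$, and such a set $X$, tangent at $q$. It carries a probability measure $\mu$ of finite $(n-\eps)$-energy. Thus $\int_{|\zeta|\leq R}|\hat\mu|^2\lesssim R^\eps$. Since $\hat\mu$ is Lipschitz, for fixed $C$ the set
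\[
Z_R=\{\zeta:|\zeta|\leq CR,\ |\hat\mu(\zeta)|\geq R^{-\eps}\}
\]
is covered by $O(R^{(n+3)\eps})$ unit balls.

\step{Step 2: Density in a small ball.}
Choose $a_0\in K_0$ all of whose neighborhoods in $K_0$ have upper box dimension at least $\kappa$. Put $J=n^2$ and $p_j(a)=qg_1\,qa\,qg_2\,qa\cdots qg_j$. We can choose $g_1,\dots,g_J\in H$ inductively so that the operators $\Ad p_j(a)$ span $\End(\g)$ for $a=a_0$, and hence uniformly for $a$ near $a_0$. For arbitrarily large $R$, this neighborhood contains an $R^{-1/2}$-separated set $A_R\subset K_0$ with at least $R^{\kappa/3}$ elements.

Let $R^{1/2}\lesssim|\zeta|\lesssim R$, and consider the $2J$ frequencies
\[
\zeta_j=\Ad(p_j(a))^{\mathsf T}\zeta,\qquad \zeta_j'=\Ad(qa)^{\mathsf T}\zeta_j.
\]
The vectors $\zeta_j/|\zeta|$ span uniformly. So if all these frequencies are known to within $O(1)$, then $a$ is known to within $O(R^{-1/2})$. Hence at most $O(R^{2J(n+3)\eps})$ elements $a\in A_R$ put all of them in $Z_R$. As $\eps$ is small, the average over $A_R$ of $\prod_j|\hat\mu(\zeta_j)\hat\mu(\zeta_j')|$ is $O(R^{-\eps})$.

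In \eqref{sum}, take as $(a_1,\dots,a_l)$ the concatenation of $\lceil(n+1)/\eps\rceil$ lists $(g_1,a,\dots,g_J,a)$, with an independent $a\in A_R$ for each list. Let $\mu_R$ be the corresponding convolution of images of $\mu$. Averaging one list at a time shows that for some choice
\[
\int_{R^{1/2}\leq|\zeta|\leq2R}|\hat\mu_R(\zeta)|\,d\zeta\lesssim R^{-1}.
\]
Let $\chi$ be a smooth cutoff equal to $1$ on $B(0,1)$ and supported in $B(0,2)$, and define $F_T$ by $\hat F_T=\chi(\cdot/T)\hat\mu_R$. Then $\|F_R-F_{\sqrt R}\|_\infty\to0$. The supports of the $\mu_R$ are uniformly bounded, so $\|F_{\sqrt R}\|_\infty\gtrsim1$. By Bernstein's inequality, $|F_{\sqrt R}|\gtrsim1$ on a ball of radius $\asymp R^{-1/2}$. On the other hand, $F_R=o(1)$ at distance $R^{-3/4}$ or more from the support of $\mu_R$. That support is therefore $R^{-3/4}$-dense in the ball.

All these supports are tangent to one compact set $K'\subset H$. We conclude that there are balls $B(h,r)$, with $h\in K'$ and $r\to0$, in which $K'$ is $o(r)$-dense.

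\step{Step 3: A covering argument.}
We may assume that the centers $h$ converge. After multiplying on the left by a fixed element of $H$, we may also assume that their limit is loxodromic and contracts strongly near its attracting flag. Let $z$ be the attracting flag of $h$, and let $B=B(z,cr)$ with $c$ small and fixed. The points $gz$, for $g\in K'\cap B(h,r)$, are $o(r)$-dense in $B$. Each $gB$ contains a ball of radius $\gtrsim r$ about $gz$. So for small $r$ the sets $gB$ cover $B$, and $B$ lies in the attractor of this family of contractions.

A nonempty closed $H$-invariant set is Zariski dense, so it contains a flag attracted to $z$ by $h$. It therefore contains $z$, the attractor, and $B$. \qed

\end{document}
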